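\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{problem}{Problem}
\numberwithin{equation}{section}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Hess}{\mathrm{Hess}\,}
\newcommand{\dv}{\mathrm{div}\,}
\newcommand{\curl}{\mathrm{curl}\,}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Lie}{\mathcal{L}}

\begin{document}
\title[Collapsing shrinkers with bounded topology]
{Collapsing four-dimensional shrinking Ricci solitons with bounded topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct complete, noncompact, simply connected gradient shrinking Ricci solitons of dimension four with Euler characteristic three and arbitrarily negative entropy. This disproves the entropy bound conjectured by Bing Wang. The solitons are asymptotically conical, so each of them models a singularity of a closed Ricci flow.
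\end{abstract}
\maketitle

\section{Introduction and main results}

In \cite{HM1,HM2}, Haslhofer and M\"uller proved a compactness theorem for four-dimensional shrinking Ricci solitons whose only hypothesis is a lower bound for the entropy. We first describe their result. A \emph{shrinker} is a complete connected Riemannian manifold $(M,g)$ with a function $f$ such that
\[
\Ric+\Hess f=\tfrac12 g,\qquad R+|\nabla f|^2=f,
\]
where $R$ is the scalar curvature. In dimension four its Perelman entropy is
\[
\mu(g):=\log\int_M(4\pi)^{-2}e^{-f}dv .
\]

\begin{thmA}[Haslhofer-M\"uller \cite{HM2}]
Let $(M_i,g_i,f_i)$ be four-dimensional shrinkers, based at minimum points of $f_i$. If $\inf_i\mu(g_i)>-\infty$, then a subsequence converges to an orbifold shrinker in the pointed orbifold Cheeger-Gromov sense.
\end{thmA}

Huang \cite{Hu} proved an $\varepsilon$-regularity theorem without the entropy bound, and used it to study how noncompact four-dimensional shrinkers might collapse. He recorded a conjecture of Bing Wang \cite[Conjecture 6.1]{Hu}, according to which such a shrinker has finite Euler characteristic, and a bound for the Euler characteristic gives a uniform lower bound for the entropy. The quotients $(S^3/\Gamma)\times\R$ must be set aside here, since dividing by $\Gamma$ lowers the entropy by $\log|\Gamma|$. So the substance of the second assertion is the following.

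\begin{problem}
Is the entropy of a simply connected, noncompact, four-dimensional shrinker bounded from below in terms of its Euler characteristic?
\end{problem}

By Theorem A, a positive answer would make each such class of shrinkers precompact. The answer is positive in the K\"ahler case, where the classification is a finite list \cite{FIK,CDS,BCCD,LW}. In this paper we show that it is negative in general, even for a fixed homotopy type.

\begin{theorem}[Existence]\label{main}
For every sufficiently large integer $n$ there is a four-dimensional shrinker $(M_n,g_n,f_n)$ with the following properties.
\begin{enumerate}
\item $M_n$ is homotopy equivalent to $S^2\vee S^2$. In particular, it is simply connected and $\chi(M_n)=3$.
\item The complement of a compact set in $M_n$ is diffeomorphic to $\{\eta\in\R^4:|\eta|>1/2\}/\Gamma_n$, where $\Gamma_n\subset SO(4)$ is cyclic of order $n^2$. There, with $g_E$ the Euclidean metric,
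\[
|\eta|^k\,|\partial^k(g_n-g_E)|\le n^{-1},\qquad k=0,1,2.
\]
\end{enumerate}
\end{theorem}

\begin{theorem}[Entropy estimate]\label{entropy}
The shrinkers of Theorem \ref{main} satisfy
\[
\mu(g_n)\le-2\log n+C
\]
with $C$ independent of $n$. The volume of a ball of any fixed radius about a minimum point of $f_n$ tends to zero.
\end{theorem}

\begin{remark}
(1) Thus the entropy bound in Theorem A cannot be replaced by fixing a simply connected homotopy type. We do not address the finiteness assertion in Wang's conjecture.

(2) The metrics $g_n$ are not K\"ahler. Indeed, by Conlon, Deruelle and Sun \cite{CDS}, a noncompact K\"ahler shrinker surface whose scalar curvature tends to zero lives on $\mathbb C^2$ or on its one-point blow-up.
\end{remark}

Together with a theorem of Stolarski \cite{St}, these results have the following consequence for the Ricci flow.

\begin{corollary}\label{flow}
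There are infinitely many pairwise non-homeomorphic four-manifolds, all homotopy equivalent to $S^2\vee S^2$, which carry models of Type I singularities of Ricci flows on closed four-manifolds. The entropies of these models tend to $-\infty$.
\end{corollary}

The proof of Theorem \ref{main} is by gluing. We start from a Ricci-flat ALE space $N$ with $\pi_1(N)=\mathbb Z_n$ and $\chi(N)=1$, which is a quotient of a Gibbons-Hawking space \cite{GH1,Su}. Its scaling deformation obstructs perturbing $N$ to a soliton with small constant $\lambda>0$. This deformation, and obstructions of this kind, are studied in \cite{Bi,BH,Oz,DO}. The generator of $\pi_1(N)$ is a closed geodesic of length comparable to $n^{-2}$, and we replace a neighborhood of it by a Riemannian Kerr space. The surgery kills $\pi_1(N)$, and the mass of the Kerr space cancels the obstruction when $\lambda$ is close to $n^{-2}$. Surgery on short circles by Schwarzschild metrics goes back to Anderson \cite{An}, and Kerr spaces are used as bubbles for Einstein metrics on $S^4$ in \cite{Kerr}. Since $N$ degenerates as $n\to\infty$, the main work is a linear estimate on $N$ which loses only a power of $\log n$.

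The paper is arranged as follows. In Section \ref{sec2} we prove the linear estimate on $N$. In Section \ref{sec3} we prove linear estimates on the Kerr space and on the Gaussian soliton. In Section \ref{sec4} we define approximate solitons and invert the linearized equation. In Section \ref{sec5} we prove Theorem \ref{main}, and in Section \ref{sec6} we deduce Theorem \ref{entropy} and Corollary \ref{flow}.

Throughout, $n$ is large, $\epsilon:=n^{-2}$ and $\delta:=1/10$. Positive constants $c,C$ do not depend on $n$, and
\[
A\lesssim B\quad\text{means}\quad A\le C(\log n)^CB.
\]
The Lichnerowicz Laplacian has the sign for which $\Delta_L=\Delta+2\Rm$ on a Ricci-flat manifold. With $\mathcal Bh:=(\dv h-\frac12d\,\mathrm{tr}\,h)^\sharp$, the linearized Ricci tensor is
\begin{equation}\label{linric}
\Ric'_g(h)=-\tfrac12\Delta_Lh+\tfrac12\Lie_{\mathcal Bh}\,g .
\end{equation}

\section{Linear estimate I}\label{sec2}

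In this section we describe the space $N$ and solve the equation $\Delta_Lh=E$ on it.

Let $p_1,\dots,p_n$ be the vertices of a regular polygon inscribed in the unit circle of the plane $\{x_3=0\}\subset\R^3$. Put
\[
d:=\min_j|x-p_j|,\quad r:=\sqrt{2|x|},\quad V_j:=\frac1{2n|x-p_j|},\quad V:=\sum_jV_j .
\]
Then $V\le 1/(2d)$ and $|\nabla V|\le V/d$. Moreover,
\begin{equation}\label{Vd}
c\,(d+\tfrac1n)\le Vd\lesssim d+\tfrac1n\ \text{ on }\{d\le1\},\qquad Vd\ge c\ \text{ on }\{d\ge\tfrac18\}.
\end{equation}
Take the circle bundle over $\R^3\setminus\{p_j\}$ with a connection form $\theta$ of period $2\pi/n$ and curvature $*dV$, and add one point over each $p_j$. The resulting manifold $\widehat N$ is simply connected and $\chi(\widehat N)=n$. The Gibbons-Hawking metric \cite{GH1}
\[
g_0=V|dx|^2+V^{-1}\theta^2
\]
is complete and hyperk\"ahler, with parallel forms $\omega_a=dx_a\wedge\theta+V{*dx_a}$.

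The symmetries of the polygon which fix the $x_3$-axis pointwise lift to isometries, the reflections reversing $\theta$. Let $G$ be the group of all these lifts; it contains the circle action. \emph{Invariant} will always mean $G$-invariant. Let $\gamma\in G$ be the lift of the rotation by $2\pi/n$ which translates the fibers over the $x_3$-axis by $2\pi/n^2$. It generates a normal subgroup of order $n$ which acts freely. We set
\[
N:=\widehat N/\langle\gamma\rangle,\qquad\text{so that}\qquad\pi_1(N)=\mathbb Z_n,\quad\chi(N)=1.
\]
We always integrate against $n^2/2\pi$ times the Riemannian measure, and write $(\cdot,\cdot)$ for the $L^2$ product. For invariant functions on $N$ this measure is $V\,dx$.

Define the length scale
\[
\sigma_0:=d\sqrt V+\frac1{n\sqrt{\log n}} .
\]
At this scale $g_0$ has uniformly bounded geometry on local covers. Indeed, where $d\ge(n\log n)^{-1}$ we unwrap the fiber and apply the Harnack inequality to $V$ on $B(x,d/2)$. Near $p_j$, the substitution $x=p_j+x'/(n\log n)$ turns $n^2\log n\cdot g_0$ into a Gibbons-Hawking metric of period $2\pi$, whose potential is $1/(2|x'|)$ plus a uniformly bounded positive harmonic function.

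For a positive weight $W$, let $\|T\|_{k,W}$ be the supremum of $W^{-1}$ times the scale-invariant $C^{k,1/2}$ norm of $T$ on these local covers. Schauder estimates hold uniformly in such norms. The notation $T=O(W)$ includes the corresponding bounds for derivatives.

Since $V=(2|x|)^{-1}(1+O(|x|^{-2}))$, the part of $N$ over $\{|x|\ge2\}$ is the exterior of a ball in $\R^4/\Gamma_n$. Here $\Gamma_n$ has order $n^2$, and it is cyclic because it is abelian and acts freely on $S^3$. In the coordinate $\eta\in\R^4$ the group $G$ acts linearly, $r=|\eta|$, and $g_0=g_E+O(r^{-4})$.

The scaling deformation of $N$ is the tensor
\[
S:=\Hess u-2g_0,\qquad\text{where}\quad u:=\frac2n\sum_j|x-p_j| .
\]

\begin{lemma}\label{S}
The tensor $S$ is smooth, trace-free and divergence-free, and $\Delta_LS=0$. Moreover $S=O(\sigma_0^{-1}(1+r)^{-3})$ and $(S,S)=16\pi$. Over $x=0$, the value of $S$ on the unit vertical vector is $-2$.
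\end{lemma}

\begin{proof}
The function $u$ is smooth on $N$. On invariant functions $\Delta_{g_0}=V^{-1}\Delta_{\R^3}$, so $\Delta_{g_0}u=8$. As $g_0$ is Ricci-flat, this gives the first sentence. The pointwise bound follows from $|\nabla u|\le C$ and interior estimates on $\{|x|\le3\}$, and from $u=r^2+O(r^{-2})$ elsewhere. The last assertion holds because $du=0$ over $x=0$.

Let $\varsigma$ be the average of $(p_j\cdot x)^2/|x|^2$ over $j$. Up to higher order terms,
\[
u=2|x|+\frac{1-\varsigma}{|x|},\qquad V=\frac1{2|x|}\Big(1+\frac{3\varsigma-1}{2|x|^2}\Big),
\]
and therefore $|\nabla u|^2_{g_0}-4u=-8|x|^{-1}+O(|x|^{-2})$. By the Bochner formula, $|S|^2=\frac12\Delta_{g_0}(|\nabla u|_{g_0}^2-4u)$. The divergence theorem now gives $(S,S)=16\pi$.
\end{proof}

In the next two proofs, $\|\cdot\|$ is the norm of $L^2(\R^3,dx)$, and derivatives of functions on $\R^3$ are Euclidean. Note that $\int_{\{d\le1\}}d^{-2}dx\lesssim1$.

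\begin{lemma}\label{hardy}
For $F\in\dot H^1(\R^3)$ we have $\|F/d\|\lesssim\|\nabla F\|$.
\end{lemma}

\begin{proof}
We use the classical Hardy inequality about the origin on $\{d\ge1/2\}$, and about $p_j$, with a cutoff, on the disjoint balls $B(p_j,2/n)$. It remains to bound $\int\rho F^2$, where $\rho=(d+1/n)^{-2}$ on $\{d<1/2\}$ and $\rho=0$ elsewhere. On its support $\rho$ is comparable to $(t+1/n)^{-2}$, with $t$ the distance to the unit circle. The potential of a circle has a logarithmic singularity, so the Newtonian potential $\Psi$ of $\rho$ satisfies $0<\Psi\le C(\log n)^2$. The lemma follows from $\int F^2(-\Delta\Psi)/\Psi\le\int|\nabla F|^2$.
\end{proof}

Fix an invariant cutoff $\chi_0$ with uniformly bounded derivatives, equal to $1$ on $\{d\le1/8\}$ and to $0$ on $\{d\ge1/4\}$. On $N$ put
\[
S':=\tfrac12\Lie_{\chi_0\nabla x_3}\,g_0,\qquad Y:=\Delta(\chi_0\nabla x_3).
\]
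Since $x_3$ is harmonic, $S'=O(\sigma_0^{-1})$, and $Y=O(1)$ is supported in $\{1/8\le d\le1/4\}$. Also $\Delta_LS'=\frac12\Lie_Yg_0$. The energy
\[
I(h):=(\nabla h,\nabla h)-2(\Rm\,h,h)
\]
controls $h$ modulo $S$ and $S'$:

\begin{proposition}\label{coercive}
For every smooth, compactly supported, invariant symmetric $2$-tensor $h$ there are $t,t'\in\R$ such that
\[
t'^2+\int_N\sigma_0^{-2}\,|h-tS-t'S'|^2\lesssim I(h).
\]
\end{proposition}

\begin{proof}
We have $V\sigma_0^{-2}\le d^{-2}$. The trace of $h$ decouples and is controlled by Lemma \ref{hardy}, so we assume that $h$ is trace-free. Then $h=\sum_a\omega_a\circ\beta_a$ with anti-self-dual forms $\beta_a$, and $\Delta_L$ acts on the $\beta_a$ as the Hodge Laplacian \cite{HP}. Write
\[
\beta_a=v_a\wedge\theta-V{*v_a},
\]
where $v_a$ is a bounded $1$-form on $\R^3$. The matrix $v=(v_a)$ is an invariant $2$-tensor on $\R^3$, and $|h|$ is a constant multiple of $|v|$. Since
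\[
d\beta_a=dv_a\wedge\theta-V\mathsf s_a\,dx_1\wedge dx_2\wedge dx_3,\qquad \mathsf s_a:=\dv v_a+2v_a\cdot\nabla\log V,
\]
the energy $I(h)$ is a positive constant times $\|\curl v\|^2+\|\mathsf s\|^2$. We normalize $I(h)\le1$.

\emph{Step 1.} Write $v=v^0+\nabla P$, where $\dv v^0=0$, $\|\nabla v^0\|=\|\curl v\|$, and $P:\R^3\to\R^3$ is equivariant. Since $\nabla P\in L^6$, the map $P$ is continuous and $|P|=O(|x|^{1/2})$. By Lemma \ref{hardy}, $\|v^0/d\|\lesssim1$. Away from the $p_j$,
\[
\Delta(VP)=V\tilde{\mathsf s},\qquad\tilde{\mathsf s}:=\mathsf s-2v^0\cdot\nabla\log V,\qquad\|\tilde{\mathsf s}\|\lesssim1 .
\]
As $V\le1/(2d)$, Lemma \ref{hardy} gives $\Phi\in\dot H^1$ with $\Delta\Phi=V\tilde{\mathsf s}$ and $\|\nabla\Phi\|+\|\Phi/d\|\lesssim1$. The map $VP-\Phi$ is harmonic off the $p_j$, locally square integrable, and decays at infinity. So it equals $\sum c_jV_j$. By equivariance $c_j=c_*p_j+c_*'e_3$. Hence
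\begin{equation}\label{decomp}
v=v^0+\nabla(\Phi/V)+c_*\nabla P_S,\qquad P_S:=\frac{\sum_jp_jV_j}{V}=x-\frac{\nabla u}{4V}.
\end{equation}

This argument also applies to $S$, whose energy is zero. Thus $\nabla P_S$ represents a nonzero multiple of $S$. Since $x_3$ is a moment map for $\omega_3$ and $d(V^{-1}\theta)=d(V^{-1})\wedge\theta-V{*d(V^{-1})}$, the matrix $\nabla(e_3/V)$ represents a fixed multiple of $\Hess x_3$.

For any map $\Psi$,
\begin{equation}\label{quot}
d^{-1}|\nabla(\Psi/V)|\le(Vd)^{-1}\big(|\nabla\Psi|+|\Psi|/d\big).
\end{equation}
By \eqref{Vd}, the $L^2$ norm of $d^{-1}\nabla(\Phi/V)$ on $\{d\ge1/8\}$ is therefore $\lesssim1$. So are those of $d^{-1}\nabla P_S$ and $d^{-1}S'$ there.

\emph{Step 2.} Call $\Psi$ \emph{good} if the $L^2$ norm of $(d+1/n)^{-1}(|\nabla\Psi|+|\Psi|/d)$ on $\{d\le1/8\}$ is $\lesssim1$. We claim that $\Phi-bx-b'e_3$ is good for some constants with $|b|+|b'|\lesssim1$.

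On each ball $B(p_j,2/n)$ solve the equation of $\Phi$ with zero boundary values, and multiply the solution by a radial cutoff equal to $1$ on $B(p_j,1/n)$. Let $\Phi_1$ be the sum of these maps. On these balls $V\lesssim1/(nd)$, so the classical Hardy inequality gives
\[
\|\nabla\Phi_1\|+\|\Phi_1/d\|\lesssim1/n .
\]
Hence $\Phi_1$ is good, and $\Phi_2:=\Phi-\Phi_1$ satisfies $\|\Delta\Phi_2\|\lesssim1$. It follows that $\|\nabla^2\Phi_2\|+\sup|\Phi_2|\lesssim1$. By equivariance $\Phi_2(p_j)=bp_j+b'e_3$, with $|b|+|b'|\lesssim1$.

The continuous map $\Psi=\Phi_2-bx-b'e_3$ vanishes at every $p_j$. By Lemma \ref{hardy}, $\int_{\{d\le1/8\}}|\nabla\Psi|^2d^{-2}\lesssim1$. The one-dimensional Hardy inequality along the rays from $p_j$, within the Voronoi cell of $p_j$, gives
\[
\int_{\{d\le1/8\}}|\Psi|^2d^{-4}\le4\int_{\{d\le1/8\}}|\nabla\Psi|^2d^{-2}.
\]
So $\Psi$ is good, which proves the claim.

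\emph{Step 3.} If the $j$-th term of $u$ is omitted, the gradient of the remaining sum at $p_j$ is $b_1p_j$, where $b_1=\frac2n\sum_{k=1}^{n-1}\sin(\pi k/n)\to4/\pi$. This gradient has Lipschitz constant $\lesssim1$ on the Voronoi cell of $p_j$, and the omitted term has gradient of length $2/n$. Thus $|\nabla u-b_1x|\lesssim d+1/n$. Also $|\nabla^2u|\le CV$, so $\nabla u-b_1x$ is good by \eqref{Vd}. Using $\nabla u/V=4(x-P_S)$, we obtain a good map $\Psi'$ such that
\[
\frac\Phi V=\frac{\Psi'}V+\frac{4b}{b_1}(x-P_S)+b'\,\frac{e_3}V .
\]
Substituting this into \eqref{decomp} on $\{d\le1/8\}$, and using \eqref{quot} and \eqref{Vd}, proves the proposition.
\end{proof}

By Lemma \ref{S} we can multiply $S$ by a cutoff function of $|x|$, independent of $n$ and compactly supported in $\R^3\setminus\{0\}$, to get a tensor $K_1$ with $(K_1,S)\ge1$.

\begin{proposition}\label{solveN}
Let $E$ be an invariant, locally H\"older symmetric $2$-tensor on $N$. Assume that $\int_{\{|x|\le1/2\}}|E|^2\le1$, and that $|E|\le\sigma_0^{-1}(1+r)^{-5}$ on $\{|x|\ge1/2\}$. Then there are an invariant $h$ and numbers $\nu,t'$, linear in $E$, such that
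\[
\Delta_Lh+\tfrac12t'\Lie_Yg_0+\nu K_1=E,\qquad(1+r)|h|+|\nu|+|t'|\lesssim1 .
\]
\end{proposition}

\begin{proof}
We have $|(E,S)|+|(E,S')|+\int\sigma_0^2|E|^2\lesssim1$, and the same is true for $K_1$. Choose $\nu$ with $(E-\nu K_1,S)=0$.

Let $\mathcal H$ be the completion of the compactly supported invariant tensors in the norm $(\nabla h,\nabla h)^{1/2}$. It contains $S$, which lies in the null space of $I$. By Proposition \ref{coercive} and $|\Rm|\le C\sigma_0^{-2}$, the form $I$ is coercive on $\mathcal H/\R S$, and $|(E-\nu K_1,h)|\lesssim I(h)^{1/2}$. Hence there is $h_0\in\mathcal H$ with $\Delta_Lh_0=E-\nu K_1$ and $I(h_0)\lesssim1$. Put $h=h_0-tS-t'S'$, where $t,t'$ minimize the left side in Proposition \ref{coercive}. Then $h$ solves the equation and $\int\sigma_0^{-2}|h|^2\lesssim1$.

For the pointwise bound, put $d'=d+(n\log n)^{-1}$. The mean of $|h|^2$ on a ball of radius $c\sigma_0$ in a local cover is at most $C/d'$ times the integral of $\sigma_0^{-2}|h|^2V\,dx$ over the projection of that ball, whose diameter is at most $Cd'$. For $d\ge1/8$ the mean is therefore $\lesssim(1+r)^{-2}$. For $d\le1/8$, the $n$ rotated copies of the projection overlap at most $C(1+nd')$ times, so the mean is $\lesssim(1/n+d')/d'\lesssim1$. Local elliptic estimates finish the proof. Near $\{|x|\le1/2\}$ we use the embedding $W^{2,2}\subset C^0$ in the three variables $x$.
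\end{proof}

\section{Linear estimate II}\label{sec3}

In this section we treat the two remaining model spaces. The Riemannian Kerr metric \cite{GH2} on $\R^2\times S^2$ is the Ricci-flat metric
\[
g_K=\Sigma\Big(\frac{ds^2}D+d\vartheta^2\Big)+\frac D\Sigma(d\tau+a\sin^2\!\vartheta\,d\varphi)^2+\frac{\sin^2\!\vartheta}\Sigma\big((s^2-a^2)d\varphi-a\,d\tau\big)^2,
\]
where $\Sigma=s^2-a^2\cos^2\vartheta$, $D=s^2-2ms-a^2$ and $s\ge s_+=m+\sqrt{m^2+a^2}$. We take $a/\sqrt{m^2+a^2}=1/n$. The smoothness conditions are then that $\varphi$ has period $2\pi$ and that
\begin{equation}\label{screw}
(\tau,\varphi)\sim\Big(\tau+\frac{2\pi}\kappa,\ \varphi+\frac{2\pi}n\Big),\qquad\kappa=\frac{\sqrt{m^2+a^2}}{2ms_+}=\frac{1+O(n^{-2})}{4m}.
\end{equation}
Let $y\in\R^3$ have polar coordinates $(s-m,\vartheta,\varphi)$, and let $g_F=|dy|^2+d\tau^2$. The length scale on the Kerr space is $|y|$. For $|y|\ge10m$,
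\begin{equation}\label{kerrexp}
g_K=g_F+H+O(m^2|y|^{-2}),\qquad H:=\frac{2m}{|y|}\big(|dy|^2-d\tau^2\big).
\end{equation}
Here $G$ acts by the translations of $\tau$ and by $(\tau,\varphi)\mapsto(-\tau,-\varphi)$. The function $\psi:=y_3=(s-m)\cos\vartheta$ is harmonic. Thus $\Hess\psi=O(m|y|^{-2})$ is a nonzero trace-free, divergence-free solution of $\Delta_Lh=0$.

The next lemma is a linearized black hole uniqueness statement, in the spirit of Carter \cite{Ca}.

\begin{lemma}\label{schw}
On the Schwarzschild space ($m=1$, $a=0$), let $h=O(s^{-\delta})$ solve $\Delta_Lh=0$. If $h$ is preserved by $\partial_\tau$, by $\partial_\varphi$ and by $(\tau,\varphi)\mapsto(-\tau,-\varphi)$, then it is a multiple of $\Hess\psi$.
\end{lemma}

\begin{proof}
For $m=1$ and $0<\beta<1$, a direct computation gives, uniformly for small $a$,
\begin{equation}\label{barrier}
\Delta s^{-\beta}=\Sigma^{-1}\partial_s(D\,\partial_ss^{-\beta})\le-c_\beta\,s^{-2-\beta}.
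\end{equation}
Since $\Rm=O(s^{-3})$, Kato's inequality and the maximum principle give $h=O(s^{-3/4})$. The trace and the divergence of $h$ are harmonic and decay, so they vanish and $\Ric'(h)=0$. This applies separately to the odd and the even part of $h$ under $\tau\mapsto-\tau$. Put $F=|\partial_\tau|$.

The odd part is $2F^2A\,d\tau$, with $A=\omega\,d\varphi$ for a function $\omega$ vanishing on the axis. Its equation is $d(F^3{*dA})=0$ on a slice $\{\tau=\mathrm{const}\}$. Integration by parts gives $dA=0$, so $\omega=0$.

Now let $h$ be even. We compute modulo $t^2$ with the metric $g_t=g+th$, which is static, axisymmetric and Ricci-flat to this order. We use Weyl's description of such metrics. The function $\varrho_t=|\partial_\tau||\partial_\varphi|$ is harmonic on the orbit surface, with a conjugate function $\psi_t$ such that $\psi_0=\psi$. The function $\log F_t$ is $g_t$-harmonic, and as a function of $(\varrho_t,\psi_t)$ it determines the metric of the orbit surface up to a constant factor.

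The form $d\psi_t$ is a linear combination of $\iota_{\partial_\varphi}{*d\partial_\tau^\flat}$ and $\iota_{\partial_\tau}{*d\partial_\varphi^\flat}$. So the variation $\dot\psi$ is smooth and $O(s^{1/4})$. Normalize $\psi_t$ to equal $\pm m_t$ at the two fixed points of the torus. The Schwarzschild solution of mass $m_t$ has the potential
\[
U_t=\frac12\log\frac{R_++\psi_t-m_t}{R_-+\psi_t+m_t},\qquad R_\pm^2=\varrho_t^2+(\psi_t\mp m_t)^2,
\]
which is also $g_t$-harmonic. We have $|\dot\varrho|\le C|h|\varrho$. We also have $|\dot\psi\mp\dot m|\le CR_\pm$, since $R_\pm$ is comparable to the squared distance near the corresponding fixed point. Hence the variation of $\log F_t-U_t$ is bounded, is harmonic off a set of codimension two, and tends to zero at infinity. So it vanishes.

The periods of $\varphi$ and $\tau$ are fixed. Smoothness along the axis therefore forces the constant factor to be $1$, and smoothness along $\{s=2\}$ then forces $\dot m=0$. Thus $h=\Lie_\xi g$ on the principal orbits, where $\xi$ is the horizontal field with $\xi\varrho=\dot\varrho$ and $\xi\psi=\dot\psi$. This field is locally bounded, and $\Delta\xi=\mathcal Bh=0$, so it is smooth. As $\xi=O(s^{1/4})$, its components satisfy $\Delta_{\R^3}\xi=O(|y|^{-11/4})$ and so tend to constants. By axial symmetry $\xi-c\nabla\psi$ decays for some $c\in\R$, and it vanishes by the maximum principle.
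\end{proof}

Fix a cutoff $\chi$ with $\chi=1$ on $[0,1/8]$ and $\chi=0$ on $[1/4,\infty)$. Put
\[
\chi_1:=\chi(|y|),\qquad\chi_m:=\chi\Big(\frac{|y|}{100m}\Big),\qquad K_2:=m^{-1-\delta}\chi_m\Hess\psi .
\]

\begin{proposition}\label{solveK}
For large $n$ and every invariant $E$ on the Kerr space, there are an invariant $h$ and a number $\nu$, linear in $E$, such that
\[
\Delta_Lh+\nu K_2=E,\qquad\|h\|_{2,|y|^{-\delta}}+|\nu|\le C\|E\|_{0,|y|^{-2-\delta}} .
\]
\end{proposition}

\begin{proof}
By scaling we take $m=1$. By \eqref{barrier} and Kato's inequality, the rough Laplacian is an isomorphism between the two weighted spaces, with uniformly bounded inverse. The curvature term is compact, so $\Delta_L$ has index zero.

We claim that $\|h\|\le C\|\Delta_Lh\|$ when $(h,K_2)=0$. Otherwise there are such tensors $h_n$, with $n\to\infty$, for which $\|h_n\|=1$ and $\|\Delta_Lh_n\|\to0$. Then $\|\Rm\,h_n\|\ge c$, so a subsequence converges locally to a nonzero solution on the Schwarzschild space, orthogonal to $K_2$. By \eqref{screw}, the circles generated by $\partial_\tau$ become dense in the torus of isometries. The limit therefore satisfies the hypotheses of Lemma \ref{schw}, which is a contradiction.

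Hence the kernel is spanned by $\Hess\psi$. The image is then the annihilator of $\Hess\psi$, and $K_2$ is uniformly transverse to it.
\end{proof}

We turn to the Gaussian soliton. Fix a nonzero bump function $\zeta\ge0$ supported in $(1,2)$. For a symmetric matrix $A$, put $Z_A:=\zeta(|\eta|)A\eta$. On $\R^4\setminus\{0\}$ we use the scale $|\eta|$ and the weight $W=\min(|\eta|,1)^{-\delta}$.

\begin{proposition}\label{solveG}
Let $1/2\le b\le2$. For every symmetric $2$-tensor $E$ there are $h$ and $A$, depending linearly and $O(4)$-equivariantly on $E$, such that
\[
\Delta h-b\,\eta\cdot\nabla h-\Lie_{Z_A}g_E=E,\qquad\|h\|_{2,W}+|A|\le C\|E\|_{0,W|\eta|^{-2}} .
\]
\end{proposition}

\begin{proof}
Let $\|E\|\le1$. The mean of $\Lie_{Z_A}g_E$ against $e^{-b|\eta|^2/2}$ is a positive multiple of $A$. So we may assume that $E$ has mean zero and take $A=0$.

Let $P_t$ be the semigroup of $\Delta-b\,\eta\cdot\nabla$, and put $h=-\int_0^\infty P_tE\,dt$. By Mehler's formula,
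\[
|P_tE(\eta)|\le C\rho^{-2}\min(\rho,1)^{-\delta},\qquad\rho:=e^{-bt}|\eta|+\min(\sqrt t,1).
\]
Since the mean is zero, also $|P_tE(\eta)|\le Ce^{-bt}(1+|\eta|)$ for $t\ge1$. Integration in $t$ gives $|h|\le CW$.

Elliptic estimates bound the derivatives for $|\eta|\le2$. For the rest, the tensor $\hat h(\eta,t)=h(\eta/\sqrt{-2bt})$ satisfies
\[
(\Delta-\partial_t)\hat h=(-2bt)^{-1}E(\eta/\sqrt{-2bt}).
\]
On $\{1/2<|\eta|<2\}\times(-2,0)$ it is bounded, and the right side is uniformly H\"older in $\eta$. The interior parabolic Schauder estimate in the space variables \cite{Br} gives the result.
\end{proof}

\section{Approximate solitons}\label{sec4}

In this section we glue the Kerr space into $N$ and combine the three linear estimates. The construction has two parameters,
\begin{equation}\label{box}
\epsilon/2\le\lambda\le2\epsilon,\qquad|z|\le1/n ,
\end{equation}
which are the soliton constant and the position of the Kerr space on the $x_3$-axis.

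Let $V_z=V(ze_3)=\frac12(1+z^2)^{-1/2}$. Over $\{|x|<1\}$ write $\theta=d\tau_0+\theta'$, in the radial gauge centered at $ze_3$, and put
\[
y=V_z^{1/2}(x-ze_3),\qquad\tau=V_z^{-1/2}\tau_0 .
\]
On $\{|y|\le1/4\}$ we then have $g_0=g_F+k+O(|y|^2)$, where
\begin{equation}\label{k}
k=c_z\,y_3\big(|dy|^2-d\tau^2\big)+c'_z\,(y_1dy_2-y_2dy_1)\,d\tau,
\end{equation}
with $c_z=-\sqrt2\,z\,(1+O(z^2))$ and $c_z'=O(z)$. In these coordinates $\gamma$ is the screw motion \eqref{screw} with $\kappa^{-1}=\epsilon V_z^{-1/2}$. This determines the mass:
\begin{equation}\label{mass}
m=\tfrac{\sqrt2}4\,\epsilon\,(1+O(n^{-2})).
\end{equation}

Let $M$ be obtained from $N$ by replacing $\{|y|\le10m\}$ with the corresponding part of the Kerr space. This is a surgery on a circle which generates $\pi_1(N)$. So $M$ is simply connected and $\chi(M)=1+2=3$. As $M$ is the interior of a compact manifold with connected boundary, it is homotopy equivalent to $S^2\vee S^2$. Define an invariant metric and an invariant vector field by
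\[
\tilde g:=g_F+\chi_1(g_K-g_F)+(1-\chi_m)(g_0-g_F),\qquad X:=\frac\lambda2(1-\chi_1)\nabla^{g_0}u .
\]
It is understood that $\tilde g=g_K$ for $|y|\le12m$, and that $\chi_1=0$ and $\tilde g=g_0$ outside $\Omega:=\{|y|\le1/4\}$.

\begin{lemma}\label{error}
On $\Omega$ we have $\Ric(\tilde g)=O(m|y|^{-2})$. More precisely,
\begin{align}
\Ric(\tilde g)&=\Ric'_{g_0}(\chi_1H)+O(m^2|y|^{-3})\quad\text{for }|y|\ge25m,\label{err1}\\
\Ric(\tilde g)&=\Ric'_{g_K}\big((1-\chi_m)k\big)+O(m|y|^{-1}).\label{err2}
\end{align}
\end{lemma}

\begin{proof}
Suppose first that $25m\le|y|\le1/8$. There
\[
\Ric(\tilde g)=\Ric(\tilde g)-\Ric(g_K)-\Ric(g_0)
\]
is a sum of terms with two derivatives, each containing both a factor $g_K-g_F=O(m/|y|)$ and a factor $g_0-g_F=O(|y|)$. The terms linear in $H$ make up $\Ric'_{g_0}(H)-\Ric'_{g_F}(H)$, and those linear in $k$ make up $\Ric'_{g_K}(k)-\Ric'_{g_F}(k)$. Since $\Ric'_{g_F}$ annihilates $H$ and $k$, the estimates follow from \eqref{kerrexp} and \eqref{k}. For $|y|\ge1/8$ we expand about $g_0$, and for $|y|\le25m$ we expand about $g_K$.
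\end{proof}

On $M$ we use the scale $\sigma$ which equals $|y|$ on $\Omega$ and $\sigma_0$ elsewhere. Define the weights
\[
w=\begin{cases}\sigma^{-\delta}&\text{on }\Omega,\\ \min(1+r,n)^{-\delta}&\text{elsewhere},\end{cases}
\qquad
w'=\begin{cases}\sigma^{-1}&\text{on }\{d\le1/4\},\\ w\sigma^{-2}&\text{elsewhere}.\end{cases}
\]
Let $\mathcal Y$ be the space of invariant symmetric $2$-tensors with the norm $\|\cdot\|_{0,w'}$. Let $\mathcal X$ be the space of pairs $(h,Z)$, where $h$ is an invariant symmetric $2$-tensor and $Z$ is an invariant vector field of the form
\[
Z=t'Y+n^{-2-\delta}\zeta(r/n)A\eta .
\]
Its norm is
\[
\|(h,Z)\|:=\|h\|_{2,w}+\|\nabla_Xh\|_{0,w'}+|t'|+|A| .
\]

For $g=\tilde g+h$, and with $\mathcal B$ taken with respect to $\tilde g$, put
\[
\mathcal F(h,Z):=\Ric(g)+\tfrac12\Lie_{X+Z-\mathcal Bh}\,g-\lambda g .
\]
Every zero of $\mathcal F$ is a Ricci soliton; we do not need $Z$ or $\mathcal Bh$ to vanish. By \eqref{linric},
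\[
\mathcal F=E_0-\tfrac12\mathcal A+Q,\qquad\mathcal A(h,Z):=\Delta_Lh-\Lie_Xh+2\lambda h-\Lie_Z\tilde g,
\]
where $E_0=\mathcal F(0,0)$ and $Q$ is at least quadratic. Outside $\Omega$ we have $E_0=\frac\lambda2S$, and $\Lie_Xh-2\lambda h$ equals $\nabla_Xh$ plus a contraction of $\lambda S$ with $h$. By Lemmas \ref{S} and \ref{error},
\begin{equation}\label{E0}
\|E_0\|_{\mathcal Y}\le C\epsilon .
\end{equation}

The term $Q$ does not involve $X$. For $\mathsf x\in\mathcal X$ of norm at most $1/n$, it satisfies
\begin{equation}\label{Qpoint}
Q(\mathsf x)=O(w^2\sigma^{-2}\|\mathsf x\|^2),
\end{equation}
together with the corresponding bound for differences. Since $w^2\sigma^{-2}\lesssim nw'$,
\begin{equation}\label{Q}
\|Q(\mathsf x)-Q(\mathsf x')\|_{\mathcal Y}\lesssim n\,(\|\mathsf x\|+\|\mathsf x'\|)\,\|\mathsf x-\mathsf x'\| .
\end{equation}

\begin{proposition}\label{inverse}
For large $n$, the map
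\[
\mathcal P:\mathcal X\times\R^2\to\mathcal Y,\qquad\mathcal P(\mathsf x,\nu_1,\nu_2):=\mathcal A\mathsf x+\nu_1K_1+\nu_2K_2,
\]
has a right inverse of norm $\lesssim1$ which depends continuously on $(\lambda,z)$.
\end{proposition}

\begin{proof}
Let $\|E\|_{\mathcal Y}\le1$. We construct an approximate preimage in three steps.

First apply Proposition \ref{solveK} to $\chi(2|y|)E$, and multiply the solution by $\chi_1$. Since $\tilde g-g_K=O(|y|)$, the error is supported in $\Omega$ and is $O(|y|^{-1-\delta})$.

Next, cut $E$ off so that it is unchanged on $\{|x|\ge4\}$ and vanishes on $\{|x|\le3\}$. Apply Proposition \ref{solveG} in the variable $\eta/n$, with $b=n^2\lambda$, and cut the solution off in $\{2\le|x|\le3\}$. The equation itself bounds the term $\nabla_Xh$ in the norm. Since $g_0=g_E+O(r^{-4})$ and $X=\lambda(\eta+O(r^{-3}))$, the error is $O(r^{-6})$ up to a term of norm $O(\epsilon)$.

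Discard that term, and multiply what remains to be solved by $1-\chi_m$. The latter changes it by $O(m)$ in norm. We are left with a tensor on $N$ which is $O(|y|^{-1-\delta})$ on $\Omega$ and $O(\sigma_0^{-1}(1+r)^{-5})$ elsewhere. Proposition \ref{solveN} and Schauder estimates give a solution $h$ with $\|h\|_{2,(1+r)^{-1}}\lesssim1$. Multiply it by $(1-\chi_m)\chi(r/n)$.

This creates three errors. The inner cutoff and the difference $\tilde g-g_0=O(m/|y|)$ contribute $\lesssim m|y|^{-3}$ on $\Omega$, which has norm $\lesssim m^\delta$. The outer cutoff contributes $\lesssim n^{\delta-1}$ in norm. So do the terms containing $X$ and $\lambda$, which are $\lesssim\epsilon\sigma_0^{-1}$ pointwise and vanish for $r\ge n$.

The total error is less than $1/2$ for large $n$, so a Neumann series gives a right inverse of norm $\lesssim1$.

We identify the manifolds for different $z$ by a smooth family of equivariant diffeomorphisms which preserve the coordinate $y/m$ near the Kerr region and are the identity on $\{|x|\ge2/3\}$. The norms for different parameters are then uniformly equivalent, and $\mathcal P$ is norm continuous in $(\lambda,z)$. A right inverse at one parameter value extends continuously to a neighborhood, with at most twice the norm. A partition of unity on the rectangle \eqref{box} patches these local families together.
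\end{proof}

\section{Existence of solitons}\label{sec5}

In this section we solve the soliton equation modulo $K_1$ and $K_2$. We then choose $\lambda$ and $z$ so that the coefficients of both tensors vanish.

\begin{proof}[Proof of Theorem \ref{main}]
For $e\in\mathcal Y$, let $(\mathsf x(e),\nu_1(e),\nu_2(e))$ be its image under the right inverse of Proposition \ref{inverse}. By \eqref{E0} and \eqref{Q}, and because $n\epsilon=1/n$, the map
\[
e\mapsto2E_0+2Q(\mathsf x(e))
\]
is a contraction of a ball of radius $C\epsilon$. Its fixed point gives $\mathsf x=(h,Z)$ and $\nu_1,\nu_2$, continuous in $(\lambda,z)$, such that
\begin{equation}\label{modK}
2\mathcal F(h,Z)=\nu_1K_1+\nu_2K_2,\qquad\|\mathsf x\|+|\nu_1|+|\nu_2|\lesssim\epsilon .
\end{equation}
We pair \eqref{modK}, in the $L^2$ product of $\tilde g$, with
\[
q_1:=(1-\chi_m)S,\qquad q_2:=\chi_1\,\mathrm{Hess}_{g_K}\psi .
\]

\emph{The error terms.} For $i=1,2$, the tensor $\Delta_Lq_i$ is supported in $\Omega$ and is $O(m|y|^{-3})$. Integration by parts, which is justified by $S=O(r^{-4})$, gives $|(\Delta_Lh,q_i)|\lesssim\epsilon^{2-\delta}$.

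Next, $|(\Lie_Xh-2\lambda h,q_i)|\lesssim\epsilon^2$. For this we use the bound for $\|h\|_{2,w}$ where $r\le n$, and the bound for $\|\nabla_Xh\|_{0,w'}$ where $r\ge n$. Also $(\Lie_Z\tilde g,q_i)=0$, since $Z$ has compact support outside $\Omega$ and $S$ is divergence-free.

By \eqref{Qpoint} and $\int_{\{d\le1\}}\sigma_0^{-3}\lesssim n$, we have
\[
|(Q,q_1)|\lesssim n\epsilon^2,\qquad|(Q,q_2)|\lesssim\epsilon^{2-2\delta}.
\]
Finally, $|\nu_2(K_2,q_1)|+|\nu_1(K_1,q_2)|\lesssim\epsilon^{2-\delta}$. Therefore, uniformly on \eqref{box},
\begin{equation}\label{reduced}
\begin{aligned}
\tfrac12\nu_1(K_1,q_1)&=(E_0,q_1)+o(\epsilon),\\
\tfrac12\nu_2(K_2,q_2)&=(E_0,q_2)+o(\epsilon/n).
\end{aligned}
\end{equation}
Both numbers $(K_i,q_i)$ are positive.

\emph{The first obstruction.} On $N$ we have
\[
\tfrac12\Lie_Xg_0-\lambda g_0=\tfrac\lambda2S-\tfrac\lambda4\Lie_{\chi_1\nabla u}\,g_0,
\]
whose product with $S$ is $8\pi\lambda$ by Lemma \ref{S}. Passing from $g_0$ and $S$ to $\tilde g$ and $q_1$ changes this by $O(\epsilon^2)$.

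For the Ricci term, note that $\mathcal B_{g_F}H=0$. So, as a distribution on $N$, the tensor $\Ric'_{g_0}(\chi_1H)$ is its pointwise value, which is integrable, plus the point mass
\[
-\tfrac12\Delta_{\R^3}H=4\pi m\,\big(|dy|^2-d\tau^2\big)\,\delta_0(y).
\]
Its product with $S$ is zero, by \eqref{linric} and Lemma \ref{S}. At $y=0$ the measure is $V\,dx=(\sqrt2+o(1))\,dy$. Since $S$ is trace-free, Lemma \ref{S} also gives
\[
\langle|dy|^2-d\tau^2,S\rangle=-2S(\partial_\tau,\partial_\tau)=4+o(1)
\]
there. By \eqref{err1} and \eqref{mass}, it follows that
\[
(\Ric(\tilde g),q_1)=-16\sqrt2\,\pi m+o(\epsilon)=-8\pi\epsilon+o(\epsilon).
\]
Hence
\begin{equation}\label{ob1}
(E_0,q_1)=8\pi(\lambda-\epsilon)+o(\epsilon).
\end{equation}

\emph{The second obstruction.} Put $\hat k=(1-\chi_m)k$. By \eqref{err2}, and since the terms of $E_0$ containing $\lambda$ are $O(\epsilon)$ on $\Omega$, we have
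\[
(E_0,q_2)=\big(\Ric'_{g_K}(\hat k),\Hess\psi\big)+O(\epsilon^2\log n).
\]
The product on the right is taken over the whole Kerr space.

The second term of \eqref{k} contributes nothing. Indeed, it is even under the isometry $y_3\mapsto-y_3$ of $g_K$, whereas $\Hess\psi$ is odd. For the first term, note that the field $\xi=y_3y-\frac12|y|^2e_3$ satisfies $\Lie_\xi g_F=2y_3|dy|^2$. So the corresponding part of $\hat k$ equals
\[
c_z\big(-\psi g_K+\Lie_{(1-\chi_m)\xi}\,g_K+O(m)\big).
\]
The Lie derivative is annihilated by $\Ric'_{g_K}$. The term $O(m)$ contributes zero after integration by parts, because $\Hess\psi=O(m|y|^{-2})$. Finally, $\Ric'_{g_K}(\psi g_K)=-\Hess\psi$. Hence
\begin{equation}\label{ob2}
(E_0,q_2)=c_z\,(\Hess\psi,\Hess\psi)+o(\epsilon/n),
\end{equation}
and $(\Hess\psi,\Hess\psi)\ge c\,n^2m^2\ge c\,\epsilon$ by scaling.

\emph{Conclusion.} By \eqref{reduced}, \eqref{ob1} and \eqref{ob2}, the function $\nu_1$ has opposite signs on the sides $\lambda=\epsilon/2$ and $\lambda=2\epsilon$ of the rectangle \eqref{box}. Likewise $\nu_2$ has opposite signs on the sides $z=\pm1/n$. By the Poincar\'e-Miranda theorem they have a common zero. There $g=\tilde g+h$ satisfies
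\[
\Ric(g)+\tfrac12\Lie_{X+Z-\mathcal Bh}\,g=\lambda g,\qquad\lambda>0 .
\]
This is an elliptic system for $h$, so $g$ is smooth. The metric is complete and has bounded curvature. The vector field grows linearly, so it is complete.

By a theorem of Naber \cite[Theorem 1.2]{Na}, a complete shrinking soliton with bounded curvature and complete vector field is a gradient shrinking soliton. Thus $g_n:=2\lambda g$ is a shrinker on $M_n:=M$. Property (1) was shown in Section \ref{sec4}. Property (2) holds in the coordinate $\sqrt{2\lambda}\,\eta$, by \eqref{modK} and $g_0=g_E+O(r^{-4})$.
\end{proof}

\section{Applications of the construction}\label{sec6}

In this section we derive the entropy estimate and the statement on singularities.

\begin{proof}[Proof of Theorem \ref{entropy}]
By Carrillo and Ni \cite{CN}, every compactly supported function $\phi$ with $\int\phi^2dv=1$ on a four-dimensional shrinker satisfies
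\[
\mu(g)\le\int\big(4|\nabla\phi|^2+R\phi^2-\phi^2\log\phi^2\big)dv-4-2\log4\pi .
\]
In the coordinates of Theorem \ref{main}, take $\phi=B\zeta(|\eta|)$ with a normalizing constant $B$. Since $|\Gamma_n|=n^2$, the constant $B^2$ is comparable to $n^2$. The first two terms of the integral are bounded independently of $n$, and the third is at most $-\log B^2+C$. This proves the entropy estimate.

Let $p$ be a minimum point of $f_n$. Then $f_n(p)=R(p)\le2$. Since $R\ge0$ by \cite{Ch}, we have $|\nabla\sqrt{f_n}|\le1/2$. Hence $f_n\le(\sqrt2+\rho/2)^2$ on $B(p,\rho)$, and
\[
\mathrm{Vol}\,B(p,\rho)\le C(\rho)\,e^{\mu(g_n)}\to0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{flow}]
The curvature of $g_n$ tends to zero at infinity, so $g_n$ is smoothly asymptotic to a cone by Munteanu and Wang \cite{MW}. By Stolarski \cite[Theorem 1.1]{St}, every asymptotically conical shrinker is the limit of parabolic rescalings of a Ricci flow on a closed manifold at a Type I singularity. The manifolds $M_n$ are pairwise non-homeomorphic, since their fundamental groups at infinity have order $n^2$. The statement on the entropies is Theorem \ref{entropy}.
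\end{proof}

\end{document}
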